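\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{eg}{Example}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tP}{\widetilde{P}}
\newcommand{\bs}{\backslash}
\newcommand{\Hom}{\operatorname{Hom}}
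\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\tr}{\operatorname{tr}}

\title[A converse to Sunada's theorem]{Strong isospectrality and a converse to Sunada's theorem from parallel tensors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that two closed Riemannian manifolds are strongly isospectral if and only if they are quotients of one simply connected manifold by representation equivalent subgroups of its isometry group. The metrics are arbitrary smooth metrics, and no common cover is assumed. It is enough to compare Laplace-type operators whose lower-order terms contract parallel tensors with the covariant derivative and the curvature. The lowest eigenvalues of these operators already determine the universal cover. In particular, strongly isospectral manifolds are locally isometric, a simply connected closed manifold is determined by its natural spectra, and in the absence of Killing fields on the universal cover every strongly isospectral pair comes from Sunada's original construction with a finite group. The proof lets parallel tensors act through a connection combining covariant differentiation with multiplication by curvature, and classifies the intertwiners of this action by a holonomy principle for a transitive anchored bundle.
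\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Sunada \cite{Su} showed that the quotients of a closed Riemannian manifold by two almost conjugate subgroups of a finite group of isometries have the same Laplace spectrum. DeTurck and Gordon \cite{DG} and B\'erard \cite{Be} extended the method to Lie groups. If $\Gamma_1,\Gamma_2$ are discrete, freely acting, cocompact subgroups of the isometry group $G$ of a manifold $\tM$, and if
\begin{equation}\label{eq-rep}
L^2(\Gamma_1\bs G)\cong L^2(\Gamma_2\bs G)
\end{equation}
as unitary representations of $G$, then the quotients $\Gamma_i\bs\tM$ are \emph{strongly isospectral}: every natural self-adjoint elliptic operator has the same spectrum on both. This covers the examples of Vign\'eras \cite{Vi} and the deformations of Gordon and Wilson \cite{GW}. See \cite{Go2} for a survey.

The converse problem asks whether strong isospectrality can arise in any other way. For the Laplacian on functions alone there are other sources. Gordon \cite{Go1} found isospectral manifolds that are not locally isometric, and Schueth \cite{Sc} found isospectral deformations of simply connected manifolds. Even the Hodge Laplacians in all degrees do not force \eqref{eq-rep}, as the lens spaces of Lauret, Miatello and Rossetti \cite{LMR} show. In the positive direction, Pesce \cite{Pe1} proved that strong isospectrality implies \eqref{eq-rep} for spherical and hyperbolic manifolds, and Lauret \cite{La} proved it for flat manifolds. Pesce \cite{Pe2} also obtained a converse for the Laplacian on functions when the covering and the group are fixed and the invariant metric is generic. These are the closest results known to us, and each of them starts from a given common cover.

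Here we solve the problem for all closed Riemannian manifolds (Theorem \ref{thm-main}): \emph{strongly isospectral manifolds have isometric universal covers, and their deck groups satisfy \eqref{eq-rep}.} Only operators of the form
\begin{equation}\label{eq-test-intro}
\nabla^*\nabla+a\cdot\nabla+b\cdot R+c
\end{equation}
on sums of tensor bundles are needed, where $R$ is the curvature and $a,b,c$ are $O(n)$-invariant tensors. We also characterize the existence of a common Riemannian cover by the lowest eigenvalues of such operators (Theorem \ref{thm-ground}). Heat coefficients cannot give these conclusions. If one of two small bumps on a flat torus is moved, the universal cover changes while every integral of a local invariant stays fixed.

Our starting point is a construction of Fang and Qi \cite{FQ}, made for the study of meromorphic open-string vertex algebras and building on work of Huang \cite{Hu}. They combine a covariant derivative and a zeroth-order operator, Clifford multiplication, into one connection $\A$ along an anchored bundle. Contracting the iterates of $\A$ with parallel tensors gives an action of an associative algebra \cite[Section 3.3]{FQ}. They also identify parallel sections with holonomy-fixed vectors for any transitive anchored bundle \cite[Section 3.1]{FQ}. We use both ideas. With multiplication by the curvature in place of Clifford multiplication, the action of parallel tensors produces the operators \eqref{eq-test-intro}. An operator intertwining the actions on two manifolds turns out to be a parallel section over the quotient of the frame bundle of $\tM$ by $G$. The relevant holonomy is the action of $G$, and this is the origin of \eqref{eq-rep} (Theorem \ref{thm-holonomy}).

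It remains to build an intertwiner out of eigenvalues. We place a product of operators around a cycle in a block matrix and read off its trace by perturbation theory. The block matrix is a version of the linearization trick of operator algebras \cite{HT}, and the passage from traces to a unitary equivalence is Specht's argument \cite{Sp}. The common cover comes from Ambrose's theorem \cite{Am}. That a spectrum together with the position of an algebra of multiplication operators can determine a metric is a theme of Connes \cite{Co}. In our setting this position is itself recovered from spectra.

Section \ref{sec-prelim} collects the definitions and the classical theorems that we use. Section \ref{sec-construction} sets up the action of parallel tensors and proves the holonomy principle for its intertwiners. Section \ref{sec-eigen} constructs intertwiners from eigenvalues. Section \ref{sec-main} contains the main theorems, their consequences, and a version for manifolds with an additional tensor field.

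\paragraph{\textbf{Notations and Conventions}} Riemannian manifolds are smooth, connected, without boundary, and of a fixed dimension $n\geq2$. We put $K=O(n)$. Representations $V,W$ of $K$ are complex, finite-dimensional and unitary, and $\widehat K$ is a set of representatives of the irreducible ones. Spectra are counted with multiplicity. The symbol $T(\se)$ denotes the tensor algebra of a vector space $\se$.

\section{Natural operators and frame bundles}\label{sec-prelim}

\subsection{Definitions}

Let $P$ be the orthonormal frame bundle of $M$. Its points are the linear isometries $p:\R^n\to T_xM$, and $K$ acts on the right. We give $P$ the product of the Riemannian measure and the Haar probability measure of the fibers. Sections of $E_V=P\times_KV$ are identified with functions $s:P\to V$ satisfying $s(pk)=k^{-1}s(p)$. Every irreducible $V$ occurs in a tensor power of $\C^n$, so $E_V$ is a direct sum of parallel subbundles of tensor bundles.

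\begin{definition}
A \emph{natural operator} from $E_V$ to $E_W$ assigns to each Riemannian manifold a differential operator $C^\infty(E_V)\to C^\infty(E_W)$, compatibly with pullback by local isometries. Two closed manifolds are \emph{strongly isospectral} if every formally self-adjoint elliptic natural operator of positive order, on every $E_V$, has the same spectrum on both.
\end{definition}

\begin{remark}
One often requires the coefficients to be universal polynomials in the curvature and its derivatives, as in \cite{St}. The operators \eqref{eq-test-intro} are of this kind. Theorem \ref{thm-main} therefore holds with either convention.
\end{remark}

\begin{definition}
Discrete cocompact subgroups $\Gamma_1,\Gamma_2$ of a Lie group $G$ are \emph{representation equivalent} if the right regular representations of $G$ on $L^2(\Gamma_1\bs G)$ and $L^2(\Gamma_2\bs G)$ are unitarily equivalent.
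\end{definition}

For $\xi\in\R^n$, let $X_\xi$ be the horizontal vector field on $P$ that projects to $p\xi$ at $p$. For $A\in\mathfrak o(n)$, let $Y_A$ be the vertical field generated by $A$. These fields are divergence free and span each tangent space of $P$. For an orthonormal basis $\xi_1,\dots,\xi_n$ of $\R^n$,
\begin{equation}\label{eq-nabla}
(\nabla^ks)(\xi_{i_1},\dots,\xi_{i_k})=X_{\xi_{i_1}}\cdots X_{\xi_{i_k}}s,
\qquad \nabla^*\nabla s=-\sum_iX_{\xi_i}^2s .
\end{equation}
The curvature tensor is a function $r:P\to\cR:=(\R^n)^{\otimes4}$ with $r(pk)=k^{-1}r(p)$.

Let $\F$ be the free group on the set $\R^n\sqcup K$. If $M$ is complete, $\F$ acts on $P$ on the right: the letter $\xi$ acts by the time-one flow of $X_\xi$, and the letter $k$ by right translation. A word in letters from $\R^n$ moves a frame by parallel transport along a broken geodesic. The action preserves the measure and commutes with Riemannian coverings and isometries. It is transitive, because any two points of $M$ are joined by a geodesic. We write
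\[
(U(w)\phi)(p)=\phi(pw),\qquad w\in\F,\ \phi\in L^2(P).
\]

\subsection{Classical theorems}

The first result is the Cartan--Ambrose--Hicks theorem, stated on frame bundles.

\begin{thm}[\cite{Am}]\label{thm-ambrose}
Let $\tM_1,\tM_2$ be complete and simply connected, with frames $q_1,q_2$. Suppose that $r_1(q_1w)=r_2(q_2w)$ for every word $w$ in letters from $\R^n$. Then some isometry $\tM_1\to\tM_2$ carries $q_1$ to $q_2$.
\end{thm}

The second is analytic perturbation theory. It applies because a first-order operator is bounded relative to a Laplace-type operator, with relative bound zero.

\begin{thm}[{\cite[Chapters II and VII]{Ka}}]\label{thm-kato}
Let $L_0$ be a self-adjoint Laplace-type operator on a Hermitian bundle over a closed manifold. Let $\Pi$ be the orthogonal projection onto $\ker L_0$, and let $Q,Q'$ have order at most one. Fix $\delta>0$ such that $L_0$ has no nonzero eigenvalue in $[-\delta,\delta]$.
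\begin{enumerate}
\item Suppose that $Q$ is formally self-adjoint. For small real $t$, the eigenvalues of $L_0+tQ$ in $(-\delta,\delta)$ are $t\mu_k+o(t)$, where $\mu_k$ runs through the eigenvalues of $\Pi Q\Pi$ on $\ker L_0$, with multiplicity.
\item Suppose that $\ker L_0=\C e$. For small $(z,z')\in\C^2$, the operator $L_0+zQ+z'Q'$ has exactly one eigenvalue $\lambda(z,z')$ of modulus less than $\delta$. It is holomorphic. It has an eigenvector that is holomorphic with values in the Sobolev space $H^2$ and equals $e$ at the origin.
\end{enumerate}
\end{thm}

In case (2), if $L_0\geq0$ and the perturbation is self-adjoint, then $\lambda$ is the lowest eigenvalue. Indeed, the quadratic form of a first-order operator is bounded by a multiple of that of $L_0+1$, so the spectrum is bounded below by $-O(|z|+|z'|)$.

\section{A geometric construction on the frame bundle}\label{sec-construction}

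\subsection{An action of parallel tensors}

Put $\se=\R^n\oplus\cR$. The associated bundle $\mathsf E=TM\oplus TM^{\otimes4}$ is anchored by the projection to $TM$. Every $E_V$ carries the $\mathsf E$-connection
\[
\A_{(\xi,\rho)}s=\nabla_\xi s+\langle\rho,R\rangle s .
\]
On the frame bundle it is given by scalar operators, the same for all $V$:
\begin{equation}\label{eq-A}
\A_a=X_\xi+\langle\rho,r\rangle,\qquad a=(\xi,\rho)\in\se .
\end{equation}
They satisfy
\begin{equation}\label{eq-equiv}
U(k)\A_aU(k)^{-1}=\A_{ka}\quad(k\in K),\qquad \A_{(\xi,\rho)}^*=\A_{(-\xi,\rho)} .
\end{equation}

A $K$-invariant element of $T(\se)\otimes\Hom(V,W)$ defines a parallel tensor on every Riemannian manifold. Following \cite{Hu,FQ}, we contract it with the iterates of $\A$. On the frame bundle this is the linear map
\[
\Phi(a_1\otimes\dots\otimes a_k\otimes f)=f\circ\A_{a_1}\cdots\A_{a_k},\qquad a_j\in\se,\ f\in\Hom(V,W).
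\]

\begin{prop}\label{prop-phi}
If $\tau\in T(\se)\otimes\Hom(V,W)$ is $K$-invariant, then $\Phi(\tau)$ is a natural operator from $E_V$ to $E_W$. For composable invariant tensors, $\Phi(\tau\tau')=\Phi(\tau)\Phi(\tau')$. The formal adjoint of $\Phi(\tau)$ is $\Phi(\tau^*)$ for an invariant tensor $\tau^*$ of the same degree, independent of the manifold.
\end{prop}

\begin{proof}
The smooth sections of $E_V$ are the $K$-invariants in $C^\infty(P)\otimes V$. By the first identity in \eqref{eq-equiv}, $\Phi(\tau)$ commutes with $K$, so it maps sections to sections. Local isometries preserve $X_\xi$ and $r$, which gives naturality. Multiplicativity is immediate from the definition. To obtain $\tau^*$, reverse the tensor factors, change the sign of each factor in $\R^n$, and take the adjoint in $\Hom(V,W)$.
\end{proof}

\begin{definition}
An \emph{elementary operator} is an operator $\Phi(\tau)$ with $\tau$ invariant and of degree at most one. Thus it has the form $a\cdot\nabla+b\cdot R+c$, with invariant $a,b,c$. A \emph{test operator} is an operator $\nabla^*\nabla+Q$ on some $E_V$, where $Q$ is elementary and formally self-adjoint.
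\end{definition}

\begin{eg}
The operators $d$ and $d^*$, the divergence, and the Stein--Weiss gradients are elementary. So is $\A$ itself, viewed as an operator from $E_V$ to $E_{\se^*\otimes V}$. By the Weitzenb\"ock formulas, the Hodge and Lichnerowicz Laplacians are test operators. Another example is $\nabla^*\nabla+t(d+d^*)$ on the bundle of all forms, for real $t$.
\end{eg}

From now on $M_1,M_2$ are closed, with frame bundles $P_1,P_2$.

\begin{definition}
An \emph{intertwiner} is a bounded operator $T:L^2(P_1)\to L^2(P_2)$ that commutes with $U(w)$ for all $w\in\F$ and with the multiplication operators $\langle\rho,r\rangle$ for all $\rho\in\cR$.
\end{definition}

\begin{lem}\label{lem-smooth}
A bounded operator $T$ is an intertwiner if and only if it commutes with $K$, maps $C^\infty(P_1)$ into $C^\infty(P_2)$, and commutes there with every $\A_a$. In this case $T\otimes1_V$ restricts to maps $T_V$ between the sections of $E_V$ over $M_1$ and $M_2$, and $T_W\Phi(\tau)=\Phi(\tau)T_V$.
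\end{lem}

\begin{proof}
An intertwiner commutes with the one-parameter groups generated by the $X_\xi$ and $Y_A$, hence with their generators. By the Sobolev embedding theorem, a function is smooth exactly when it lies in the domain of every product of these generators. This proves one direction.

Conversely, for smooth $\phi$ the derivative of $t\mapsto U(-t\xi)TU(t\xi)\phi$ in $L^2(P_2)$ is
\[
U(-t\xi)(TX_\xi-X_\xi T)U(t\xi)\phi=0 .
\]
So $T$ commutes with $U(\xi)$, and it is an intertwiner. The last assertion follows from the definition of $\Phi$.
\end{proof}

\subsection{Holonomy principle for intertwiners}\label{subsec-holonomy}

Suppose for the moment that $M_i=\Gamma_i\bs\tM$, where $\tM$ is simply connected and $\Gamma_i\subset G=\Isom(\tM)$. The Lie group $G$ acts freely and properly on the frame bundle $\tP$ of $\tM$, and this action commutes with $\F$. The quotient
\[
B=G\bs\tP
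\]
is a compact manifold, and $P_i=\Gamma_i\bs\tP\to B$ is a fiber bundle with fiber $\Gamma_i\bs G$. Hence $\Gamma_i$ is cocompact in $G$, and $G$ is unimodular. Let $\varrho_i$ be the right regular representation on $\cH_i=L^2(\Gamma_i\bs G)$.

For a function $\phi$ on $P_i$ and $q\in\tP$, define a function on $\Gamma_i\bs G$ by $\phi_q(\Gamma_ig)=\phi(\Gamma_igq)$. Then
\begin{equation}\label{eq-fiber}
\phi_{hq}=\varrho_i(h)\phi_q\quad(h\in G),\qquad (U(w)\phi)_q=\phi_{qw}\quad(w\in\F).
\end{equation}
In particular, $\|\phi_q\|$ depends only on the image of $q$ in $B$. The measure on $\tP$ is $G$-invariant, so there is a smooth positive measure $\nu$ on $B$ with
\begin{equation}\label{eq-fubini}
\|\phi\|_{L^2(P_i)}^2=\int_B\|\phi_q\|_{\cH_i}^2\,d\nu .
\end{equation}
Thus $\phi\mapsto(\phi_q)_q$ identifies $L^2(P_i)$ with the space of $G$-equivariant maps $\tP\to\cH_i$ whose norm is square integrable on $B$.

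\begin{thm}[Holonomy principle for intertwiners]\label{thm-holonomy}\hfill
\begin{enumerate}
\item If the universal covers of $M_1$ and $M_2$ are not isometric, every intertwiner is zero.
\item If $M_i=\Gamma_i\bs\tM$ as above, the formula
\begin{equation}\label{eq-transplant}
(T\phi)_q=\Theta\,\phi_q
\end{equation}
is a bijection between intertwiners $T$ and bounded $G$-equivariant operators $\Theta:\cH_1\to\cH_2$. The operator $T$ is unitary if and only if $\Theta$ is. Every intertwiner commutes with multiplication by $C(B)$.
\end{enumerate}
\end{thm}

\begin{proof}
We first show that $T$ commutes with a large algebra of functions. Give $\cR^\F$ the product topology, and define continuous maps
\[
\kappa_i:P_i\to\cR^\F,\qquad \kappa_i(p)=\bigl(r_i(pw)\bigr)_{w\in\F}.
\]
The set $Z=\kappa_1(P_1)\cup\kappa_2(P_2)$ is compact and Hausdorff. Multiplication by $p\mapsto\langle\rho,r_i(pw)\rangle$ is the operator $U(w)\langle\rho,r_i\rangle U(w)^{-1}$, so it commutes with $T$. The corresponding coordinate functions are real and separate the points of $Z$. The Stone--Weierstrass theorem gives
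\begin{equation}\label{eq-linear}
T\bigl((f\circ\kappa_1)\phi\bigr)=(f\circ\kappa_2)\,T\phi\qquad\text{for all }f\in C(Z).
\end{equation}

Suppose that the universal covers are not isometric. By Theorem \ref{thm-ambrose}, applied to lifts of frames, the compact sets $\kappa_1(P_1)$ and $\kappa_2(P_2)$ are disjoint. Take $f$ equal to $1$ on the first and $0$ on the second. Then \eqref{eq-linear} says that $T=0$. This proves (1).

Now let $M_i=\Gamma_i\bs\tM$. Both maps $\kappa_i$ factor through one continuous map from $B$ onto $Z$. This map is injective by Theorem \ref{thm-ambrose}, so it is a homeomorphism. By \eqref{eq-linear}, $T$ commutes with $C(B)$.

Next, we localize $T$ to the fibers. Let $\phi$ be smooth. Then $T\phi$ is smooth by Lemma \ref{lem-smooth}. For $u\in C(B)$, the inequality $\|T(u\phi)\|\leq\|T\|\,\|u\phi\|$ and \eqref{eq-fubini} give
\[
\int_B|u|^2\,\|(T\phi)_q\|^2\,d\nu\leq\|T\|^2\int_B|u|^2\,\|\phi_q\|^2\,d\nu .
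\]
Both fiber norms are continuous on $B$, and $u$ is arbitrary. Hence $\|(T\phi)_q\|\leq\|T\|\,\|\phi_q\|$ for every $q$. Every smooth function on the fiber $\Gamma_1\bs G$ extends smoothly to $P_1$. So there is a unique bounded operator $\Theta_q:\cH_1\to\cH_2$ with $\Theta_q\phi_q=(T\phi)_q$ for all smooth $\phi$.

By \eqref{eq-fiber},
\[
\Theta_{qw}\phi_{qw}=(U(w)T\phi)_q=(TU(w)\phi)_q=\Theta_q\phi_{qw},
\qquad
\Theta_{hq}\varrho_1(h)\phi_q=\varrho_2(h)\Theta_q\phi_q .
\]
The first identity gives $\Theta_{qw}=\Theta_q$. Since $\F$ is transitive on $\tP$, the operator $\Theta=\Theta_q$ does not depend on $q$. The second identity then says that $\Theta$ is $G$-equivariant.

Finally, let $\Theta$ be any bounded equivariant operator. Composition with $\Theta$ preserves equivariant maps on $\tP$, so \eqref{eq-transplant} defines a bounded operator $T$. It commutes with $U(w)$ by \eqref{eq-fiber}. It commutes with the curvature because $r$ descends to $B$. The two constructions are mutually inverse. They respect composition and adjoints, so they match unitary operators with unitary operators.
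\end{proof}

\begin{remark}
The fields $X_\xi$ and $Y_A$ descend to $B$ and make $B\times(\R^n\oplus\mathfrak o(n))$ a transitive anchored bundle. Differentiation along them on $\tP$ is a connection, along this anchored bundle, on the Hilbert bundles with fibers $\cH_i$. A word $w$ with $qw=hq$ is a loop in $B$ with holonomy $\varrho_i(h)$, where we also allow jumps by reflections in $K$. Part (2) says that intertwiners are parallel sections, and that these are the holonomy-fixed elements of one fiber. This is the principle of \cite[Section 3.1]{FQ} in infinite rank. An ordinary connection on $B$ would not do: for the round sphere, $B$ is a point and the holonomy is $O(n+1)$.

Formula \eqref{eq-transplant} is the transplantation of B\'erard \cite{Be}. The localization argument is modeled on the proof of Mackey's imprimitivity theorem.
\end{remark}

\section{Intertwiners from eigenvalues}\label{sec-eigen}

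\subsection{Compressions and cyclic systems}

A \emph{label} is a pair $\alpha=(V,\lambda)\in\widehat K\times\R$. For a closed manifold $M$, let
\[
H_\alpha(M)=\ker(\nabla^*\nabla-\lambda)\subset C^\infty(E_V),
\]
and let $\Pi_\alpha$ be the orthogonal projection onto this finite-dimensional space, which may be zero. Given $\beta=(W,\mu)$ and an elementary operator $Q$ from $E_V$ to $E_W$, we call
\[
Q_{\beta\alpha}=\Pi_\beta Q:H_\alpha(M)\to H_\beta(M)
\]
a \emph{compression}. A \emph{monomial} is a composable product of compressions, possibly empty. It is \emph{closed} if it starts and ends at the same label. A monomial is specified independently of $M$, and by Proposition \ref{prop-phi} its adjoint is again a monomial.

\begin{lem}\label{lem-assemble}
Let $T_\alpha:H_\alpha(M_1)\to H_\alpha(M_2)$ be linear maps of norm at most one, with $T_\beta Q_{\beta\alpha}=Q_{\beta\alpha}T_\alpha$ for all compressions. Then there is an intertwiner $T$ inducing every $T_\alpha$. If all $T_\alpha$ are unitary, so is $T$.
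\end{lem}

\begin{proof}
By the Peter--Weyl theorem, the maps $s\otimes v^*\mapsto\sqrt{\dim V}\,v^*(s)$ give an orthogonal decomposition
\[
L^2(P_i)=\widehat{\bigoplus_{\alpha=(V,\lambda)}}H_\alpha(M_i)\otimes V^* .
\]
Put $T=\bigoplus T_\alpha\otimes1$. It is bounded, commutes with $K$, and is unitary if all $T_\alpha$ are.

Consider the elliptic operator $-\sum X_{\xi_i}^2-\sum Y_{A_j}^2$ on $P_i$, where $\{A_j\}$ is an orthonormal basis of $\mathfrak o(n)$. On $H_\alpha(M_i)\otimes V^*$ it acts by $\lambda$ plus the Casimir eigenvalue of $V$. It follows that $T$ is bounded on every Sobolev space, and that the algebraic sum of the spaces $H_\alpha(M_1)\otimes V^*$ is dense in $C^\infty(P_1)$. By Lemma \ref{lem-smooth}, it suffices to show that $T\A_a\phi=\A_aT\phi$ for $\phi=v^*(s)$ with $s\in H_\alpha(M_1)$.

Let $Q$ be elementary from $E_V$ to $E_W$, with $W\in\widehat K$. For every label $\beta=(W,\mu)$,
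\[
\Pi_\beta T_WQs=T_\beta Q_{\beta\alpha}s=Q_{\beta\alpha}T_\alpha s=\Pi_\beta QT_Vs .
\]
Hence $T_WQs=QT_Vs$. Now decompose $\se^*\otimes V=\bigoplus_jW_j$ into irreducibles. The components $Q_j$ of $\A$ are elementary operators from $E_V$ to $E_{W_j}$. If $w_j^*$ is the restriction of the linear form $a\otimes v^*$ to $W_j$, then $\A_a\phi=\sum_jw_j^*(Q_js)$. Therefore
\[
T\A_a\phi=\sum_jw_j^*(T_{W_j}Q_js)=\sum_jw_j^*(Q_jT_Vs)=\A_aT\phi .\qedhere
\]
\end{proof}

We next encode a closed monomial in a family of test operators. Let $m\geq1$, and take labels $\alpha_j=(V_j,\lambda_j)$ for $0\leq j\leq m$ with $\alpha_m=\alpha_0$. For $1\leq j\leq m$, let $Q_j$ be elementary from $E_{V_j}$ to $E_{V_{j-1}}$. These data define the closed monomial
\begin{equation}\label{eq-monomial}
\omega=\Pi_{\alpha_0}Q_1\Pi_{\alpha_1}Q_2\cdots\Pi_{\alpha_{m-1}}Q_m\Pi_{\alpha_0}.
\end{equation}
Choose real numbers $c_0,\dots,c_{m-1}$. On $\bigoplus_{j=0}^{m-1}E_{V_j}$ define
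\begin{equation}\label{eq-cyclic}
L_0=\bigoplus_{j=0}^{m-1}(\nabla^*\nabla+c_j),\qquad (Qs)_{j-1}=Q_js_j\quad(1\leq j\leq m),
\end{equation}
where $s_m=s_0$. Then $L_0+zQ+\bar zQ^*$ is a test operator for every $z\in\C$.

\subsection{A unitary intertwiner from full spectra}

\begin{prop}\label{prop-unitary}
If every test operator has the same spectrum on $M_1$ and $M_2$, then there is a unitary intertwiner.
\end{prop}

\begin{proof}
We first show that every closed monomial has the same trace on $M_1$ and $M_2$. For the empty monomial this is the equality $\dim H_\alpha(M_1)=\dim H_\alpha(M_2)$, which holds because $\nabla^*\nabla$ is a test operator.

For the monomial \eqref{eq-monomial}, put $c_j=-\lambda_j$ in \eqref{eq-cyclic}. Then $\ker L_0=\bigoplus_jH_{\alpha_j}$. Let $C$ be the compression of $Q$ to this kernel. Fix $\theta\in\R$, and apply Theorem \ref{thm-kato}(1) to
\[
L_0+t\bigl(e^{i\theta}Q+e^{-i\theta}Q^*\bigr),
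\]
with the same $\delta$ on both manifolds. The spectra agree for all $t$. Hence the Hermitian matrix $e^{i\theta}C+e^{-i\theta}C^*$ has the same eigenvalues for $M_1$ and $M_2$. In particular, the trigonometric polynomial
\[
\tr\bigl(e^{i\theta}C+e^{-i\theta}C^*\bigr)^m
\]
is the same for both. Its coefficient of $e^{im\theta}$ is $\tr C^m$. The diagonal blocks of $C^m$ are the $m$ cyclic permutations of $\omega$, so $\tr C^m=m\tr\omega$. This proves the claim.

Now let $J$ be a finite set of labels. The free $*$-algebra generated by the projections $\Pi_\alpha$ and the compressions $Q_{\beta\alpha}$, with $\alpha,\beta\in J$, acts on the finite-dimensional Hilbert spaces $\bigoplus_{\alpha\in J}H_\alpha(M_i)$. A product of generators has trace zero unless it is a closed monomial. So the two representations have the same character. Being $*$-representations, they are completely reducible, and hence equivalent. The unitary part of an equivalence is again an equivalence. It commutes with the $\Pi_\alpha$, so it consists of unitary maps $T_\alpha$, $\alpha\in J$, satisfying
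\begin{equation}\label{eq-J}
T_\beta Q_{\beta\alpha}=Q_{\beta\alpha}T_\alpha\qquad(\alpha,\beta\in J).
\end{equation}

For each label, the unitary maps $H_\alpha(M_1)\to H_\alpha(M_2)$ form a nonempty compact space. In the product of these spaces, \eqref{eq-J} defines a nonempty closed subset that decreases as $J$ grows. By compactness, some family satisfies \eqref{eq-J} for all $J$. Lemma \ref{lem-assemble} completes the proof.
\end{proof}

\subsection{A nonzero intertwiner from lowest eigenvalues}

\begin{definition}
A \emph{weakly coupled family} is a family of test operators $L_0+tQ$, $t\in\R$, on a bundle $E_{\C\oplus V}$ of the following form. The operator $Q$ is elementary and formally self-adjoint, and
\[
L_0=\nabla^*\nabla\oplus(\nabla^*\nabla+c),
\]
where $c$ is a positive definite $K$-invariant endomorphism of $V$.
\end{definition}

On a closed manifold $M$, the kernel of such an $L_0$ is spanned by the constant function $e=\operatorname{vol}(M)^{-1/2}$ in the first summand. We write $e_1,e_2$ for these functions on $M_1,M_2$. They span the spaces $H_o(M_i)$, where $o=(\C,0)$.

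\begin{prop}\label{prop-nonzero}
Suppose that, for each weakly coupled family, the lowest eigenvalues on $M_1$ and $M_2$ agree for all sufficiently small $|t|$. Then there is a nonzero intertwiner.
\end{prop}

\begin{proof}
We first show that
\begin{equation}\label{eq-state}
\langle\omega e_1,e_1\rangle=\langle\omega e_2,e_2\rangle
\end{equation}
for every closed monomial $\omega$ at the label $o$. This is clear for the empty monomial. Otherwise write $\omega$ as in \eqref{eq-monomial}, with $\alpha_0=o$. In \eqref{eq-cyclic} take $c_0=0$ and $c_1,\dots,c_{m-1}>0$.

On each manifold, let $\lambda(z,z')$ be the eigenvalue of $L_0+zQ+z'Q^*$ given by Theorem \ref{thm-kato}(2). For fixed $\theta$ and small real $t$, the number $\lambda(te^{i\theta},te^{-i\theta})$ is the lowest eigenvalue of a weakly coupled family. So its Taylor series in $t$ is the same on both manifolds, for every $\theta$. Comparing Fourier coefficients in $\theta$ shows that all Taylor coefficients of $\lambda(z,z')$ agree.

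We compute the coefficient of $z^m$. Set $z'=0$, and let $(s_0,\dots,s_{m-1})$ be the holomorphic eigenvector. The eigenvalue equation reads
\[
(\nabla^*\nabla+c_j-\lambda)s_j=-zQ_{j+1}s_{j+1}\qquad(0\leq j\leq m-1),
\]
with $s_m=s_0$. For $j\geq1$, the operator on the left is invertible from $H^2$ to $L^2$ when $z$ is small. Solve successively for $s_{m-1},\dots,s_1$ in terms of $s_0$, and pair the equation for $j=0$ with $e$. Since $s_0=e+O(z)$ in $H^2$ and $\lambda=O(z)$, we obtain
\[
\lambda(z,0)=(-1)^{m-1}z^m\bigl\langle Q_1G_1Q_2\cdots G_{m-1}Q_me,\,e\bigr\rangle+O(z^{m+1}),
\qquad G_j=(\nabla^*\nabla+c_j)^{-1}.
\]
So the inner product on the right is the same on $M_1$ and $M_2$ for all positive $c_1,\dots,c_{m-1}$.

As an operator from $L^2$ to $H^2$, the resolvent $G_j$ is meromorphic in $c_j$, with residue $\Pi_{\alpha_j}$ at $c_j=-\lambda_j$. The equality therefore continues analytically in each variable. Taking the residues at $c_j=-\lambda_j$, one variable at a time, gives \eqref{eq-state}.

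Now let $H'_\alpha(M_i)\subset H_\alpha(M_i)$ be the span of the vectors $\omega e_i$, where $\omega$ runs through the monomials from $o$ to $\alpha$. For two such monomials,
\[
\langle\omega e_i,\omega'e_i\rangle=\langle\omega'^*\omega e_i,e_i\rangle
\]
does not depend on $i$, by \eqref{eq-state}. Hence $\omega e_1\mapsto\omega e_2$ defines a unitary map $H'_\alpha(M_1)\to H'_\alpha(M_2)$. Extend it by zero on the orthogonal complement, and call the result $T_\alpha$.

The subspaces $H'_\alpha$ are preserved by all compressions. The adjoint of a compression is a compression, so their orthogonal complements are preserved too. Thus the $T_\alpha$ commute with all compressions. Lemma \ref{lem-assemble} gives an intertwiner $T$ with $Te_1=e_2$.
\end{proof}

\section{The converse theorem and its consequences}\label{sec-main}

\subsection{Strong isospectrality and common covers}

\begin{thm}\label{thm-main}
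For closed Riemannian manifolds $M_1$ and $M_2$, the following are equivalent.
\begin{enumerate}
\item $M_1$ and $M_2$ are strongly isospectral.
\item Every test operator has the same spectrum on $M_1$ and $M_2$.
\item There is a unitary intertwiner $L^2(P_1)\to L^2(P_2)$.
\item There are a complete simply connected Riemannian manifold $\tM$ and representation equivalent subgroups $\Gamma_1,\Gamma_2$ of $\Isom(\tM)$, acting freely, such that $M_i$ is isometric to $\Gamma_i\bs\tM$.
\end{enumerate}
\end{thm}

\begin{proof}
Test operators are natural, elliptic and self-adjoint, so (1) implies (2). Proposition \ref{prop-unitary} shows that (2) implies (3). Theorem \ref{thm-holonomy} shows that (3) implies (4).

That (4) implies (1) is the theorem of Sunada, DeTurck--Gordon and B\'erard. We recall how it follows in our notation. By Theorem \ref{thm-holonomy}, there is a unitary intertwiner $T$, and it commutes with $C(B)$. On $\tM$, write a natural operator as $D=\sum_ka_k\cdot\nabla^k$, where $a_k$ is symmetric in its $k$ tangent indices. The coefficients $a_k$ are unique, so they are $G$-invariant. As functions on $\tP$ they therefore descend to $B$. By \eqref{eq-nabla} and Lemma \ref{lem-smooth}, the unitary operator $T_V$ commutes with $D$ on smooth sections, and so does its inverse. The spectra of $D$ agree.
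\end{proof}

\begin{thm}\label{thm-ground}
Two closed Riemannian manifolds have isometric universal covers if and only if, for each weakly coupled family $L_0+tQ$, their lowest eigenvalues agree for all sufficiently small $|t|$. In particular, the lowest eigenvalues of the test operators determine the universal cover.
\end{thm}

\begin{proof}
If the lowest eigenvalues agree, Proposition \ref{prop-nonzero} gives a nonzero intertwiner. By Theorem \ref{thm-holonomy}(1), the universal covers are isometric.

Conversely, let $M_i=\Gamma_i\bs\tM$. Let $\Theta:\cH_1\to\cH_2$ send a function to the constant function with the same mean value. It is $G$-equivariant, and the associated intertwiner satisfies $T1=1$. For small $t$, the operator $L_0+tQ$ on $M_1$ has a lowest eigenvector $s(t)$ close to $e_1$. So $T_{\C\oplus V}s(t)$ is nonzero, and by Lemma \ref{lem-smooth} it is an eigenvector on $M_2$ with the same eigenvalue. This eigenvalue is close to zero. By Theorem \ref{thm-kato}(2) it is the lowest one on $M_2$.
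\end{proof}

\begin{cor}
Strongly isospectral closed manifolds are locally isometric. They are isometric in each of the following cases:
\begin{enumerate}
\item $M_1$ is simply connected;
\item every isometry of the universal cover of $M_1$ is a deck transformation.
\end{enumerate}
\end{cor}

\begin{proof}
Write $M_i=\Gamma_i\bs\tM$ as in Theorem \ref{thm-main}. In case (1), $M_1=\tM$ covers $M_2$. In case (2), $\Gamma_2\subset\Gamma_1$, so $M_2$ covers $M_1$. The volumes are equal by Weyl's law, so the covering has degree one.
\end{proof}

\begin{cor}\label{cor-finite}
Let $M_1,M_2$ be strongly isospectral, and suppose that the universal cover of $M_1$ has no nonzero Killing field. Then there are a closed manifold $M_0$, a finite group $F$ of isometries of $M_0$, and freely acting subgroups $F_1,F_2\subset F$ such that $M_i=F_i\bs M_0$ and
\[
|F_1\cap\mathcal C|=|F_2\cap\mathcal C|\qquad\text{for every conjugacy class }\mathcal C\subset F .
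\]
\end{cor}

\begin{proof}
The group $G$ is discrete, so the compact spaces $\Gamma_i\bs G$ are finite. Let $N$ be the intersection of all conjugates of $\Gamma_1\cap\Gamma_2$ in $G$. It is normal and of finite index. Put $M_0=N\bs\tM$, $F=G/N$ and $F_i=\Gamma_i/N$. By Theorem \ref{thm-main}, the permutation representations of $F$ on $F_1\bs F$ and $F_2\bs F$ are equivalent. Equality of their characters is the stated condition.
\end{proof}

\begin{remark}
By a theorem of Eberlein \cite{Eb}, the universal cover of a closed negatively curved manifold is either symmetric or has discrete isometry group. So Corollary \ref{cor-finite} applies to every closed negatively curved manifold that is not locally symmetric. Some hypothesis is needed for $F$ to be finite, as the continuous families of \cite{GW} show. For constant curvature, Theorem \ref{thm-main} recovers the results of \cite{Pe1,La}.
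\end{remark}

\subsection{Manifolds with an additional tensor field}

Fix a finite-dimensional orthogonal representation $\mathcal S$ of $K$, and consider pairs $(M,S)$ with $S$ a smooth section of $P\times_K\mathcal S$. Natural operators may now depend on $S$, and isometries are required to preserve it. In the definition of $\A$, replace $\cR$ by $\cR\oplus\mathcal S$ and $r$ by $(r,S)$. Test operators then acquire a term linear in $S$.

\begin{thm}
With these conventions, Theorems \ref{thm-main} and \ref{thm-ground} hold for pairs $(M_i,S_i)$, with $G$ the group of isometries of the universal cover that preserve the lifted tensor field.
\end{thm}

\begin{proof}
The group $G$ is closed in $\Isom(\tM)$ and contains the deck groups, so Section \ref{subsec-holonomy} applies to it. Only the use of Theorem \ref{thm-ambrose} needs a comment. Suppose that $(r_1,S_1)(q_1w)=(r_2,S_2)(q_2w)$ for all $w\in\F$. Ambrose's isometry carries $q_1w$ to $q_2w$ for all $w$. Since $\F$ is transitive, it carries $S_1$ to $S_2$. All other steps use only that $r$ is a smooth $K$-equivariant function on the frame bundle which is invariant under $G$.
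\end{proof}

This includes scalar potentials, orientations and almost complex structures. It also includes a closed three-form $H$, which together with the metric describes an exact Courant algebroid with a generalized metric. The twisted Hodge Laplacian considered in \cite{FQ} is one of the natural operators of such a pair.

\begin{remark}
Our proof uses tensor bundles of all degrees, first-order couplings between them, and the curvature term in \eqref{eq-test-intro}. We do not know whether the curvature term can be omitted in Theorem \ref{thm-main}. The theorem also leaves open whether the Hodge Laplacians alone determine the local geometry.
\end{remark}

\end{document}
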